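\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}}

\title{Partitioning edge-coloured hypergraphs into\\ $\Theta(r\log r)$ monochromatic tight cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k\ge2$ be fixed and let $n$ be at least a suitable power of $r$. We prove that every $r$-edge-coloured complete $k$-uniform hypergraph on $n$ vertices has a vertex partition into $O(r\log r)$ monochromatic tight cycles, and that this is best possible up to the constant. The lower bound is new even for graphs, where our results determine the order of magnitude in the cycle partition problem of Erd\H os, Gy\'arf\'as and Pyber. For host hypergraphs of any size with bounded independence number, we obtain the same upper bound if $k=2$ and lose a factor of $\log\log r$ if $k\ge3$. Along the way we show that a $k$-uniform hypergraph without tight cycles has $O(n^{k-1}\log n\log\log n)$ edges.
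\end{abstract}

\section{Introduction and main results}

How many monochromatic cycles are needed to partition the vertices of an $r$-edge-coloured complete graph? If vertices and edges count as cycles, the answer for two colours is two, as conjectured by Lehel and proved by Bessy and Thomass\'e \cite{BT}. Erd\H os, Gy\'arf\'as and Pyber \cite{EGP} gave the general bound $O(r^2\log r)$, which Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy and Szemer\'edi \cite{GRSS} reduced to $100r\log r$ for sufficiently large complete graphs. The conjecture of \cite{EGP} that the answer is $r$ was disproved by Pokrovskiy \cite{Pok}. Recently Li and Wang \cite{LW} found colourings that need $(1-o(1))r\log\log r$ cycles, and colourings of balanced complete bipartite graphs that need $\Omega(r\log r)$.

A \emph{tight cycle} in a $k$-uniform hypergraph ($k$-graph) is a cyclic sequence of more than $k$ distinct vertices, any $k$ consecutive ones of which form an edge. \emph{Tight paths} are the linear analogue. In partitions, single vertices are also accepted as cycles and paths. Bustamante, Corsten, Frankl, Pokrovskiy and Skokan proved a conjecture of Gy\'arf\'as in the following stronger form.

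\begin{thm}[\cite{BCFPS}]\label{thm:old}
For all $k,r,\alpha$ there is a least integer $c(k,r,\alpha)$ such that each $r$-edge-coloured $k$-graph with independence number at most $\alpha$ has a vertex partition into at most $c(k,r,\alpha)$ monochromatic tight cycles.
\end{thm}

Their proof uses hypergraph regularity and gives very large bounds. For complete $k$-graphs (the case $\alpha=k-1$) with sufficiently many vertices, Bandyopadhyay and Lo \cite{BL} showed that $(2r)^{2^{k+4}}+2^{k+8}r\log(2r)$ cycles suffice. For graphs, S\'ark\"ozy \cite{Sar} proved $c(2,r,\alpha)=O((\alpha r)^2\log(\alpha r))$.

Our first theorem gives the correct order of magnitude for complete hosts in every uniformity.

\begin{thm}\label{thm:complete}
For every $k\ge2$ there is some $C=C(k)$ such that the following hold for all $r\ge2$.
\begin{enumerate}[(i)]
\item If $n\ge r^C$, then every $r$-edge-coloured $K_n^{(k)}$ has a vertex partition into at most $Cr\log r$ monochromatic tight cycles.
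\item If $n\ge r^2$, then some $r$-edge-colouring of $K_n^{(k)}$ has no vertex partition into fewer than $C^{-1}r\log r$ monochromatic tight paths or cycles.
\end{enumerate}
\end{thm}

The second covers the whole range of Theorem \ref{thm:old}, with no assumption on the number of vertices.

\begin{thm}\label{thm:main}
For all $r\ge3$ and $\alpha\ge k-1$,
\[
c(k,r,\alpha)=\begin{cases}
O\big(\alpha^2\, r\log(\alpha r)\big)&\text{if }k=2,\\[2pt]
O_k\big(\alpha^{k-1}(\alpha+\log\log r)\,r\log(\alpha r)\big)&\text{if }k\ge3.
\end{cases}
\]
\end{thm}

Thus $c(2,r,\alpha)=\Theta_\alpha(r\log r)$, and for fixed $k\ge3$ and $\alpha$ we know $c(k,r,\alpha)$ up to a factor $O(\log\log r)$. We have not been able to remove this factor, and we do not claim that the dependence on $\alpha$ is optimal. The factor $\log\log r$ enters only through the following Tur\'an-type theorem.

\begin{thm}\label{thm:turan}
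For every $k\ge2$ there is some $C=C(k)$ such that, for $n\ge3$ and $d\ge C\log n\log\log n$, every $k$-graph with $n$ vertices and at least $dn^{k-1}$ edges contains a tight cycle on at least $d/C$ vertices.
\end{thm}

Letzter \cite{Let}, building on work of Sudakov and Tomon \cite{ST}, showed that $d\ge C(\log n)^5$ forces a tight cycle, and B.~Janzer \cite{Jan} showed that $d=\Omega(\log n/\log\log n)$ is necessary when $k\ge3$. For $d$ linear in $n$, long tight cycles were found by Allen, B\"ottcher, Cooley and Mycroft \cite{ABCM}.

As in \cite{BCFPS}, there is a consequence for \emph{$p$-th powers} of tight cycles, in which any $k+p-1$ consecutive vertices span a clique. Their partition number turns out to be polynomially equivalent to a Ramsey number.

\begin{cor}
Let $k,p\ge2$, $r\ge3$ and $\alpha\ge k-1$, and consider all $r$-edge-coloured $k$-graphs with independence number at most $\alpha$. Let $R$ be the least number of vertices that forces a monochromatic clique of order $k+p-1$ in them. Then the worst-case number of monochromatic $p$-th powers of tight cycles needed to partition them lies between $R-1$ and $O_{k,p}(R^{k+p+1})$.
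\end{cor}

\begin{proof}
An example on $R-1$ vertices without such a clique can only be partitioned into single vertices. For the upper bound we use the reduction from \cite{BCFPS}. The monochromatic cliques of order $k+p-1$ form an $r$-edge-coloured hypergraph with independence number less than $R$, whose monochromatic tight cycles give the required powers. Colouring the $k$-subsets of $[r]$ by their least elements shows that $r<R$. Now apply Theorem \ref{thm:main}.
\end{proof}

The upper bounds are proved in Section \ref{sec:upper} and the lower bound in Section \ref{sec:lower}.

\section{The proof of the upper bounds}\label{sec:upper}

We use the absorption method of \cite{EGP} and, like \cite{BCFPS}, a sequence of smaller and smaller absorbers whose length is bounded by the independence number. No regularity lemma is needed.

For a complete host the plan is as follows. We set aside an absorber containing a flexible set $X$ of size $n/r^{O(1)}$, and remove $O(r\log r)$ long cycles, leaving a set $Z$ for which $|X|/|Z|$ is a large power of $r$. The tools for this are in Sections \ref{sec:paths} and \ref{sec:method}. In Section \ref{sec:lemmas} we show that $O(r)$ further cycles raise the ratio $|X|/|Z|$ to a fixed power greater than one. After $O(\log r)$ such rounds the ratio is exponential in $r^2$. We can then afford to build a connecting structure for each colour, cover nearly all of $Z$ by an unbounded number of paths, and join the paths of each colour into one cycle. Another $O(\log r)$ rounds deal with what remains. In a general host these steps may fail, but each failure enlarges a family of independent sets, so there are at most $\alpha$ failures.

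\subsection{Notation}

Logarithms are natural. A \emph{$p$-random} set contains each vertex independently with probability $p$. We regard an $m$-partite $m$-graph as a set $H\subset V_1\times\dots\times V_m$, and its tight paths visit the parts in cyclic order. We write $H[B]$ for the set of edges inside $B$, and $H-Q$ for the set of edges avoiding $Q$.

An \emph{$i$-line} of $H$ is a maximal non-empty set of edges that agree outside coordinate $i$, and $\ell_i(H)$ is the number of $i$-lines. We call $H$ \emph{$(d_i)$-thick} if it is non-empty and, for each $i$, all $i$-lines have at least $d_i$ edges. If all $d_i$ equal $d$, we say \emph{$d$-thick}. If $H$ is $(d_i)$-thick and $|Q\cap V_i|<d_i$ for all $i$, then $H-Q$ is $(d_i-|Q\cap V_i|)$-thick. (It is non-empty because the coordinates of an edge can be moved out of $Q$ one at a time.)

\subsection{Finding connecting paths}\label{sec:paths}

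We use a variant of the expanders of Sudakov and Tomon \cite{ST}. Call $H$ an \emph{$N$-expander} if $|H|\le N$ and every non-empty $S\subset H$ satisfies
\[
\sum_{L}\min\{|L\cap S|,|L\setminus S|\}\ \ge\ \frac{|S|}{4\log N}\log\frac{|H|}{|S|},
\]
where $L$ runs over the lines of $H$ in all $m$ directions.

\begin{lemma}\label{lem:expander}
Let $N\ge3$, and let $H$ be an $m$-partite $m$-graph with $1\le|H|\le N$ and $\ell_i(H)\le|H|/d_i$ for all $i$. Then $H$ contains a $(d_i/4m)$-thick $N$-expander.
\end{lemma}

\begin{proof}
Put $D_i=d_i/4m$ and $\lambda=1/(4\log N)$. For $S\subset H$, let $w(S)$ be the sum of $\min\{|L\cap S|,D_i\}$ over all $i$ and all $i$-lines $L$. Choose a non-empty $H'\subset H$ minimising $w(H')/|H'|+\lambda\log|H'|$. Comparison with $H$ shows that $\theta:=w(H')/|H'|\le1/2$. By minimality,
\[
w(S)\ge\theta|S|+\lambda|S|\log(|H'|/|S|)\ge\theta|S|\qquad\text{for all }S\subset H'.
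\]
So deleting an edge from $H'$ lowers $w$ by at most $\theta<1$, and hence all $i$-lines of $H'$ have more than $D_i$ edges. Moreover $w(S)+w(H'\setminus S)-w(H')\ge\lambda|S|\log(|H'|/|S|)$. This gives the expansion, since $\min\{a,D\}+\min\{b,D\}-\min\{a+b,D\}\le\min\{a,b\}$.
\end{proof}

The next lemma connects any two edges of an expander through a random set. We track the expected logarithm of the size of a reachable set as the sampling probability grows. This potential is used in Lin's short proof \cite{Lin} of the rainbow cycle theorem of Alon, Buci\'c, Sauermann, Zakharov and Zamir \cite{ABSZZ}. An extra difficulty here is that the reachable edges lie in a random induced subgraph, which need not expand.

\begin{lemma}\label{lem:connect}
There is an absolute constant $C_0$ with the following property. Let $m\ge2$, $N\ge16$, $0<p\le1/2$ and $d\ge p^{-C_0m}\log N\log\log N$. Let $H$ be a $d$-thick $m$-partite $N$-expander, let $a,b\in H$ be disjoint or equal, and let $R$ be a $p$-random set of vertices. With probability at least $1/2$ there is a sequence $P$ of at least $pd/16$ vertices of $R$ such that $aPb$ is a tight path (if $a\ne b$) or $aP$ is a tight cycle (if $a=b$).
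\end{lemma}

\begin{proof}
We write $x\lesssim y$ if $x\le p^{-O(m)}y$, with an absolute constant that does not depend on $C_0$. All norms are $\ell^1$-norms, and indices of parts are taken modulo $m$. Let $A$ be a $q$-random set, where $p/4\le q\le p/2$.

Call a vertex set $B$ \emph{full} if, for each $i$, every $i$-line $L$ has at least $p|L|/8$ edges whose $i$-th vertex lies in $B$. By Chernoff's bound, each of $A$ and $R$ fails to be full with probability at most $mNe^{-pd/32}\le1/d$.

Let $U_i(B)\subset H[B]$ be the set of last edges of tight paths $aP$ in which $P$ has at least $pd/16$ vertices, lies in $B\setminus b$, and ends in $V_i$. These sets increase with $B$. Put
\[
M(B)=\sum_i|U_i(B)|,\qquad u_i^B=\frac{\mathbf 1_{U_i(B)}}{M(B)},\qquad I(B)=\sum_{v\in B}\Big(1-\frac{M(B-v)}{M(B)}\Big),
\]
with $u_i^B=0$ and $I(B)=0$ if $M(B)=0$. If $B$ is full, a greedy construction shows that $M(B)>0$. Our potential is
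\[
h(q)=\Ex\log\frac{m|H|+1}{M(A)+1}\in[0,\log(mN+1)].
\]
Differentiating this polynomial in $q$ (the Margulis--Russo formula) gives
\begin{equation}\label{eq:russo}
-qh'(q)=\Ex\sum_{v\in A}\log\frac{M(A)+1}{M(A-v)+1}\ge\frac12\,\Ex I(A).
\end{equation}
For $f\colon H\to\mathbb R$ let $\nabla f=\sum_L|L|^{-1}\sum_{e,e'\in L}|f(e)-f(e')|$, and let $\nabla_Bf$ be the same sum restricted to $e,e'\in H[B]$.

\step{Step 1 (The reachable set is nearly closed)}
Let $B$ be full, put $\beta=8(I(B)+2)/(pd)$, and let $\Pi_i$ be the operator that averages over the $i$-lines of $H[B]$. These lines have at least $pd/8$ edges. Replacing the $i$-th vertex of $e\in U_{i-1}(B)$ by $v$ along such a line gives an edge of $U_i(B)$, unless $v\in a\cup b$ or $e\notin U_{i-1}(B-v)$. So the mass of $\Pi_iu_{i-1}$ outside $U_i(B)$, summed over $i$, is at most $\beta$. On $U_i(B)$ we have $\Pi_iu_{i-1}\le u_i$. Since averaging preserves mass, the numbers $\e_i=\|\Pi_iu_{i-1}-u_i\|$ have sum at most $2\beta$.

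Consider an $i$-line of $H[B]$ on which $U_{i-1}(B)$ has density $x$. In units of $1/M(B)$, the mean of $|u_{i-1}-\Pi_iu_{i-1}|$ on it is $2x(1-x)$, while $|\Pi_iu_{i-1}-u_i|\ge\min\{x,1-x\}$ everywhere on it. Hence $\|u_{i-1}-u_i\|\le3\e_i$. It follows that $u_m$ is within $6\beta$ of each $u_i$, and within $8\beta$ of $\Pi_iu_{i-1}$, which is constant on $i$-lines of $H[B]$. Writing $u^B=u_m^B$, we conclude that
\[
\|u^B\|\ge1/m-6\beta\qquad\text{and}\qquad\nabla_Bu^B\le16m\beta .
\]
Call $B$ \emph{good} if it is full and $\beta\le1/(12m)$. As $\nabla_Bu^B\le2m$ for every $B$, Markov's inequality and \eqref{eq:russo} give
\begin{equation}\label{eq:good}
\Prob(A\text{ is not good})+\Ex\nabla_Au^A\lesssim(1-h'(q))/d .
\end{equation}

\step{Step 2 (Return to the whole expander)}
Define $F_A(e)=u^{A\cup e}(e)$ for all $e\in H$. Let $e,e'$ be distinct edges on a line, with $e\setminus e'=\{x\}$ and $e'\setminus e=\{v\}$, and put $B=A\cup e\cup e'$. Then
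\[
|F_A(e)-F_A(e')|\le|u^B(e)-u^B(e')|+|u^B(e)-u^{B-v}(e)|+|u^B(e')-u^{B-x}(e')|.
\]
The set $B$ is distributed as $A$ conditioned on $e\cup e'\subset A$, an event of probability $q^{m+1}$. The pair $(e,v)$ determines $e'$, and $\sum_{v\in B}\|u^B-u^{B-v}\|\le2I(B)$ for every $B$. Summing over all pairs, we get
\[
\Ex\nabla F_A\le q^{-m-1}\,\Ex\big(\nabla_Au^A+4I(A)/d\big)\lesssim(1-h'(q))/d.
\]
In the same way, $\Ex\|F_A\|=q^{-m}\Ex\|u^A\|\le q^{-m}$.

For $f\ge0$ with mean $\bar f=\|f\|/|H|$, let
\[
\Ent f=\sum_{e\in H}f(e)\log\frac{f(e)}{\bar f}=\sum_{e\in H}\Big(f(e)\log\frac{f(e)}{\bar f}-f(e)+\bar f\Big).
\]
All terms of the last sum are non-negative. Expansion implies $\Ent f\le4\log N\cdot\nabla f$ for indicator functions. This extends to all $f\ge0$: write $f$ as a positive combination of indicators of nested sets, and note that $\nabla$ is additive over this decomposition, while $\Ent$ is subadditive by the log-sum inequality. Thus
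\begin{equation}\label{eq:ent}
\Ex\Ent F_A\lesssim(1-h'(q))\log N/d.
\end{equation}

\step{Step 3 (A differential inequality)}
Let $W(A)=\{e:e\in U_m(A\cup e)\}$ be the support of $F_A$. Suppose that $A$ is good. On $U_m(A)$ the function $F_A$ equals $1/M(A)$ and has mass at least $1/(2m)$. Keeping only the terms of $\Ent F_A$ inside $U_m(A)$, or only those outside $W(A)$, gives respectively
\[
\log\frac{|H|}{M(A)}\le2m\Ent F_A+1+\log\|F_A\|\qquad\text{and}\qquad1-\frac{|W(A)|}{|H|}\le2m\Ent F_A .
\]
Put $w(q)=\Ex(1-|W(A)|/|H|)$. By \eqref{eq:good}, \eqref{eq:ent} and $1+\log x\le x$, there are positive numbers $D\lesssim1$ and $\kappa\lesssim\log N/d$ such that
\[
h(q)\le D+\kappa(1-h'(q))\qquad\text{and}\qquad w(q)\le\kappa(1-h'(q))
\]
on $[p/4,p/2]$. For large $C_0$ we have $\kappa\le p^{C_0m/2}/\log\log N$. The first inequality says that $(h(q)-D-\kappa)e^{q/\kappa}$ is non-increasing, so
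\[
h(3p/8)\le D+\kappa+e^{-p/(8\kappa)}\log(mN+1)\le D+2 .
\]
Hence $-h'(q)\le8(D+2)/p$ for some $q\in[3p/8,p/2]$. As $w$ is non-increasing, we get $w(p/2)\lesssim\kappa$, and so $w(p/2)\le8^{-m-1}$ for large $C_0$.

\step{Step 4 (Meet in the middle)}
Define $W'$ like $W$, with $a$ and $b$ exchanged and the order of the parts reversed. Split $R$ at random into disjoint sets $A,A'$, each of which is $(p/2)$-random. The event $e\in W(A)\cap W'(A')$ depends only on the vertices outside $e$. So the expected number of edges of $H[R]$ for which it fails is at most $\frac14(p/8)^m|H|$. If $R$ is full, restricting one coordinate at a time shows that $|H[R]|\ge(p/8)^m|H|$. Thus, with probability at least $1/2$, some $e\in H[R]$ lies in $W(A)\cap W'(A')$. The corresponding paths from $a$ to $e$ and from $e$ to $b$ have their remaining vertices in $A$ and $A'$ respectively, and we glue them along $e$.
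\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:turan}]
Take a $k$-partite subgraph with at least $k^{-k}dn^{k-1}$ edges. It has at most $n^{k-1}$ lines in each direction. Apply Lemma \ref{lem:expander} with $N=n^k$, and then Lemma \ref{lem:connect} with $p=1/2$ and $a=b$.
\end{proof}

\subsection{Absorption method}\label{sec:method}

For the rest of Section \ref{sec:upper}, $G$ is an $r$-edge-coloured $k$-graph with independence number at most $\alpha$, constants may depend on $k$, and
\[
\rho=r\alpha^{k-1}.
\]
By adding unused colours we may assume that $r$ is large in terms of $k$. Put $n_0=C\rho$ if $k=2$ and $n_0=C\rho\log\rho\log\log\rho$ otherwise, where $C$ is a large constant.

Let $U\subset V(G)$ with $|U|\ge2\alpha$. Take a $(2\alpha/|U|)$-random subset of $U$ and delete a vertex from each of its edges. The result is independent, so $2\alpha-(2\alpha/|U|)^ke(G[U])\le\alpha$. Hence
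\begin{equation}\label{eq:dense}
\text{$U$ spans at least $|U|^k/(2^k\rho)$ edges of one colour.}
\end{equation}

\begin{lemma}\label{lem:greedy}
For all $U\subset V(G)$ and $T\ge2$, there are $O(\rho\log T)$ disjoint monochromatic tight cycles in $U$ that miss at most $\max\{|U|/T,n_0\}$ vertices of $U$.
\end{lemma}

\begin{proof}
By \eqref{eq:dense}, any $u\ge n_0$ vertices contain a monochromatic tight cycle of length $\Omega(u/\rho)$. For $k\ge3$ this follows from Theorem \ref{thm:turan}. For $k=2$ it follows from the theorem of Erd\H os and Gallai \cite{EG} that a graph of average degree $d\ge2$ has a cycle of length at least $d$. Remove such cycles repeatedly.
\end{proof}

The next lemma is a form of dependent random choice (compare \cite{CFS}). It lets us use almost all of the neighbourhood of a random $(k-1)$-tuple, and it allows a different loss in each part.

\begin{lemma}\label{lem:embed}
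For all $k,\Delta$ there is some $C_1=C_1(k,\Delta)\ge1$ with the following property. Let $H\subset X_1\times\dots\times X_k$, $E_1\ge\dots\ge E_k\ge2$ and $t\ge1$, where $|X_i|\ge E_i^{C_1}t$ for all $i<k$. Let $x$ be a random element of $X_1\times\dots\times X_{k-1}$ such that, given $x_1,\dots,x_{i-1}$, each value of $x_i$ has probability at most $E_i/|X_i|$. Then the following holds with probability at least $1-1/E_k$.

Let $Y\subset\{z:(x,z)\in H\}$, and let $Q$ consist of at most $t$ vertices from each of $X_1,\dots,X_{k-1}$. Let $F$ be a $k$-partite $k$-graph of maximum degree at most $\Delta$, with parts $F_1,\dots,F_k$ of size at most $t$ and $|F_k|\le|Y|-|X_k|/E_k$. Then $F$ has an embedding into $H-Q$ that maps each $F_i$ into $X_i$, and $F_k$ into $Y$.
\end{lemma}

\begin{proof}
Put $w=k\Delta$ and $\gamma_i=E_i^{-c_i}$, with constants $1=c_k\ll c_{k-1}\ll\dots\ll c_1\ll C_1$. Given $F$, let $\varphi$ send the vertices of each $F_j$ independently and uniformly into $X_j$. For $u\in F_i$ with $i<k$, define
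\[
T_u=\{y\in X_i:(x_1,\dots,x_{i-1},y,\varphi(f_{i+1}),\dots,\varphi(f_k))\in H\text{ for all }f\in F\text{ with }f_i=u\}.
\]
Let $\cB_u$ be the event that $x_i\in T_u$ and $|T_u|<\gamma_i|X_i|$. Since $T_u$ is determined by $\varphi$ and $x_1,\dots,x_{i-1}$, we have $\Prob(\cB_u)\le E_i\gamma_i$. The function $x\mapsto\Prob(\cB_u\mid x)$ depends only on $i$ and on the isomorphism type of the set of edges at $u$, and there are $O(1)$ such types. By Markov's inequality, with probability at least $1-1/E_k$ we therefore have
\[
\Prob(\cB_u\mid x)\le O(E_i^2\gamma_i)<(\gamma_{i+1}/2w)^w
\]
simultaneously for all $F$, $i$ and $u\in F_i$. Fix such an $x$.

We fix the values of $\varphi$ one by one, going through $F_k,F_{k-1},\dots,F_1$. When treating a vertex of $F_j$, we forbid the images that multiply the conditional probability of some $\cB_u$ by more than $2w/\gamma_j$. A vertex affects at most $w$ events, so at most $\gamma_j|X_j|/2$ images are forbidden. An event $\cB_u$ with $u\in F_i$ depends on at most $w$ vertices, all in parts $F_j$ with $j>i$. Hence its conditional probability stays below $1$.

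Each vertex of $F_k$ has more than $\gamma_k|X_k|$ unused images in $Y$, and we pick one that is not forbidden. Each $u\in F_i$ with $i<k$ is mapped into $T_u$. When we reach $u$, the earlier choices guarantee that $x_i\in T_u$ and that $\cB_u$ has failed. So $|T_u|\ge\gamma_i|X_i|>4t$, and $T_u$ contains a vertex that is not forbidden, not used and not in $Q$.
\end{proof}

\begin{definition}
An \emph{absorber} of \emph{capacity} $t$ is a set $A\subset V(G)$ with a \emph{flexible set} $X\subset A$ of size at least $t$ such that, for every $Q\subset X$ with $|Q|\le t$, the set $A\setminus Q$ has a partition into at most $2k+1$ monochromatic tight cycles.
\end{definition}

The crowns used in \cite{BCFPS} are not $k$-partite, so density alone does not force them. We build a $k$-partite absorber from Montgomery's template instead.

\begin{thm}[Montgomery \cite{Mon}]\label{thm:template}
There is a constant $\Delta_0$ such that for every large $h$ there is a bipartite graph of maximum degree at most $\Delta_0$, with classes $S$ and $Y\sqcup Y'$ where $|S|=3h$ and $|Y|=|Y'|=2h$, in which $S$ has a perfect matching to $Y\cup Y''$ for every $h$-element set $Y''\subset Y'$.
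\end{thm}

\begin{lemma}\label{lem:absorber}
There is a constant $C_2$ such that every $U\subset V(G)$ with $|U|\ge\rho^{C_2}$ contains an absorber of capacity at least $|U|/\rho^{C_2}$.
\end{lemma}

\begin{proof}
We claim that, for a large constant $B$ and any $t\ge1$, every set of $u\ge\rho^Bt$ vertices contains a monochromatic copy of every $k$-partite $k$-graph with parts of size at most $t$ and maximum degree at most $k\Delta_0$. Indeed, by \eqref{eq:dense} and averaging, it contains disjoint sets $X_1,\dots,X_k$ of size $\lfloor u/k\rfloor$ between which some colour has density at least $1/(2\rho)$. With probability at least $1/(4\rho)$, a uniform $x\in X_1\times\dots\times X_{k-1}$ has at least $|X_k|/(4\rho)$ neighbours in this colour. So Lemma \ref{lem:embed} with all $E_i=8\rho$ proves the claim.

Let $h=\lfloor|U|/(4\rho^B)\rfloor$ and $t=\lfloor h/\rho^B\rfloor$. Take a tight cycle on $3hk$ vertices, and identify every $k$-th vertex with an element of the set $S$ in Theorem \ref{thm:template}. Let $W$ be the set of its other vertices. In each edge, replace the vertex of $S$ by each of its neighbours in $Y\cup Y'$ in turn. By the claim, $U$ contains a monochromatic copy of the resulting $k$-graph on $W\cup Y\cup Y'$. Choose $X\subset Y'$ of size $h+t$ and put $A=W\cup Y\cup X$.

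Let $Q\subset X$ with $|Q|\le t$. By the claim, $X\setminus Q$ contains monochromatic tight cycles of all lengths between $2k$ and $t$ that are divisible by $k$. So at most one such cycle and fewer than $2k$ single vertices cover all but exactly $h$ vertices of $X\setminus Q$. The matching from Theorem \ref{thm:template} turns the rest of $A\setminus Q$ into one tight cycle.
\end{proof}

\subsection{Absorption lemmas}\label{sec:lemmas}

We build the partition gradually. At any time we have some disjoint monochromatic tight cycles, whose vertices are called \emph{used}, and some disjoint absorbers that have been \emph{set aside}. The cycles meet the absorbers only in their flexible sets. The set of all other vertices is denoted by $Z$. The \emph{cost} of a step is the number of new cycles plus $2k+1$ times the number of new absorbers. If no capacity is exceeded, we can stop at any time with a partition whose size is at most the total cost plus $|Z|$. Put $C_3=C_1(k,k)+1$.

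\begin{definition}
A \emph{frame} of \emph{order} $s$ consists of disjoint sets $X_1,\dots,X_s\subset V(G)\setminus Z$, numbers $E_1\ge\dots\ge E_s\ge1$, and an $(|X_i|/E_i+2|Z|)$-thick set $\Omega\subset X_1\times\dots\times X_s$ whose elements are independent sets of unused vertices. It has \emph{strength} $K$ if
\[
|X_i|\ge(KE_i)^{C_3}|Z|\qquad\text{for all }i.
\]
Its \emph{defect} is the proportion of pairs $(\omega,z)\in\Omega\times Z$ for which $\omega\cup\{z\}$ is independent. In the frame of order $0$, the set $\Omega$ consists of the empty tuple, and we put $E_1=1$.
\end{definition}

All our steps obey the following rule.
\begin{equation}\label{eq:rule}
\text{If $t$ vertices leave $Z$, then at most $2t$ vertices of each $X_i$ become used.}
\end{equation}
So deleting the newly used vertices from $\Omega$ leaves a frame, and we do this without comment. If $|Z|$ drops by a factor $T$, the strength grows by a factor $T^{1/C_3}$. When a set $X_i$ joins the frame, it will lie in a flexible set with capacity at least $2|Z|$ reserved for it. By \eqref{eq:rule}, this is never exceeded.

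A \emph{type} is a pair $\tau=(J,c)$, where $J$ is a $(k-1)$-subset of $[s]$ and $c$ is a colour. Let $H_\tau$ be the set of $(\omega,z)\in\Omega\times Z$ for which $\{\omega_j:j\in J\}\cup\{z\}$ is an edge of colour $c$. Every pair not counted by the defect lies in some $H_\tau$. Since $s\le\alpha$, there are at most $\rho$ types, and $s+1\le\rho$.

\begin{lemma}\label{lem:round}
Suppose that a frame has strength $K\ge\rho^2$ and defect at most $\eta$, where $\eta\ge K^{-1/2}$. Then at cost at most $3\rho$ we can reduce $Z$ to a set of size at most $3\eta|Z|$.
\end{lemma}

\begin{proof}
Let $X_j^\circ$ be the set of vertices of $X_j$ that occur in $\Omega$, so $|X_j^\circ|\ge|X_j|/E_j\ge(KE_j)^{C_3-1}|Z|$. Choose $\omega\in\Omega$ uniformly. Given all other coordinates, each value of $\omega_j$ has probability at most $E_j/|X_j|$. By averaging, the same holds given any subset of the other coordinates. For each type $(J,c)$, apply Lemma \ref{lem:embed} to the edges of colour $c$ between the sets $X_j^\circ$ ($j\in J$) and $Z$. Use the parameters $KE_j$ ($j\in J$) and $K$, together with $\Delta=k$, $t=|Z|$ and $x=(\omega_j)_{j\in J}$.

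Since $\rho/K<1/2$, there is an $\omega$ that satisfies the conclusion for all types and forms an independent set with at most $2\eta|Z|$ vertices of $Z$. Partition the other vertices of $Z$ into sets $Y_\tau\subset\{z:(\omega,z)\in H_\tau\}$. Treat the types in turn, with $Q$ recording the vertices used so far. If $\lfloor|Y_\tau|-|Z|/K\rfloor\ge2$, embed a tight cycle with this many vertices in each part. In either case, after taking at most two single vertices, at most $|Z|/K$ vertices of $Y_\tau$ remain. Finally, $\rho/K\le\eta$.
\end{proof}

Repeating Lemma \ref{lem:round} until $Z$ is empty would take about $\log\log|Z|$ rounds. The next lemma removes this dependence on $|Z|$. Spending one cycle per colour while shrinking the large side is in the spirit of the one-sided coverings of bipartite graphs in \cite{GRSS2}. Put
\[
K_1=\exp(\rho^2)\qquad\text{and}\qquad n_1=\exp(\rho^5).
\]

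\begin{lemma}\label{lem:hub}
Suppose that a frame has strength $K_1^2$ and $E_1\le\exp(\rho^4)$. At cost $O(\rho)$ we can obtain a frame of the same order and strength $K_1$ such that $|Z|\le n_1$ or the defect is at least $1/2$. Each $X_i$ is replaced by a subset, and each $E_i$ grows by a factor of at most $K_1$.
\end{lemma}

\begin{proof}
Let $m=s+1$, and let $E_i^0$ be the initial value of $E_i$. We maintain a frame with
\begin{equation}\label{eq:inv}
E_i\le K_1E_i^0\qquad\text{and}\qquad|X_i|\ge(K_1^2E_i^0)^{C_3}|Z|\qquad(i\le s),
\end{equation}
which therefore has strength $K_1$. The set $\Omega$ will only shrink. As long as $n:=|Z|>n_1$ and the defect is less than $1/2$, choose a type $\tau$ with $|H_\tau|\ge|\Omega|n/(2\rho)$. Perform Step 1 if $\tau$ has not been chosen before, and Step 2 otherwise. Note that $m\le\rho\le(\log n)^{1/5}$.

\step{Step 1 (Build a connecting structure)}
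At least $n/(4\rho)$ vertices of $Z$ have degree at least $|\Omega|/(4\rho)$ in $H_\tau$. Among them, set aside an absorber of capacity at least $n/\rho^{O(1)}$. Call its flexible set $X_m$, and put $E_m=1$. Then $H=H_\tau\cap(\Omega\times X_m)$ satisfies $\ell_i(H)|X_i|\le4\rho E_i|H|$ for all $i\le m$.

We first make the parts small. Choose independent uniform subsets $X_i'\subset X_i$ of size $\min\{|X_i|,n^2\}$, and let $H'$ be the subgraph of $H$ that they induce. An $i$-line survives only if its $m-1$ fixed vertices are chosen, so $\Ex\,\ell_i(H')|X_i'|\le4\rho E_i\,\Ex|H'|$. Hence some outcome has $H'\ne\emptyset$ and $\sum_i\ell_i(H')|X_i'|/(4\rho E_i)\le m|H'|$. By Lemma \ref{lem:expander}, $H'$ contains an $n^{2m}$-expander $G_\tau$ that is $(d_i)$-thick, where $d_i=|X_i'|/(\rho^4E_i)$. As $n>n_1$, the sets $X_i'$ still satisfy \eqref{eq:inv}. In particular $d_i\ge8n$ for $i\le s$, and also $d_m\ge\sqrt n$.

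Let $T=\lceil\log^2n\rceil$ and $p=(\log n)^{-B}$ for a large constant $B$. Among the vertices that occur in $G_\tau$, choose disjoint sets $R_1,\dots,R_T$ by assigning each vertex independently to each $R_j$ with probability $Tp$. Let $R$ be their union. Lemma \ref{lem:connect} applies to $G_\tau$ and $p$, because it only requires thickness $\exp(O(\rho\log\log n))\le\sqrt n$. Each $R_j$ can be coupled to contain $T$ independent $p$-random sets, and $Tn^{4m}2^{-T}$ is tiny. Using also Chernoff's bound, we can fix an outcome in which
\begin{enumerate}[(a)]
\item for all $j$ and all disjoint $a,b\in G_\tau$, there is a tight path $aPb$ in $G_\tau$ with $P\subset R_j$;
\item for each $i$, at most half the edges of any $i$-line of $G_\tau$ have their $i$-th vertex in $R$;
\item $|R\cap X_m|+T$ is at most the capacity of the new absorber.
\end{enumerate}
For $i\le s$, replace $X_i$ by $X_i'$ and $E_i$ by $\rho^5E_i$. Replace $\Omega$ by the projection of $G_\tau-R$ to the first $s$ coordinates. Its $i$-lines have at least $d_i/2\ge d_i/\rho+2n$ elements, so we have a frame. Since Step 1 occurs at most $\rho$ times and $\rho^{5\rho}\le K_1$, \eqref{eq:inv} is maintained. The set $R$ avoids the new $\Omega$ and $Z$, so it stays reserved for $\tau$.

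\step{Step 2 (Remove a path)}
Since $\Omega\times Z$ is $n$-thick, we have $\ell_i(H_\tau)\le2\rho|H_\tau|/n$ for all $i$. By Lemma \ref{lem:expander}, $H_\tau$ has an $(n/8\rho^2)$-thick subgraph. In it we greedily find a tight path
\[
\omega^0z_1\omega^1z_2\cdots z_t\omega^t\qquad\text{with }t=\lceil n/\rho^3\rceil,\ \omega^j\in\Omega,\ z_j\in Z.
\]
Store it as a path of type $\tau$, and delete its vertices from $Z$ and $\Omega$. As $t+1\le2t$, we still have a frame.

\step{Step 3 (Join the paths)}
When the process has stopped, consider a type $\tau=(J,c)$ with at least one stored path, together with the objects built for it in Step 1. Each path reduced $|Z|$ by at least a $\rho^{-3}$ fraction, so there are at most $T$ paths of type $\tau$. Their end tuples lie in the projection of $G_\tau$.

Arrange these paths cyclically. Suppose that the $j$-th ends with $\omega$ and the next starts with $\omega'$. Choose distinct $y,y'\in X_m\setminus R$ with $(\omega,y),(\omega',y')\in G_\tau$, using a new $y$ for each $j$. By (a) there is a tight path $\omega yP\omega'y'$ with $P\subset R_j$. Insert $yP$ between $\omega$ and $\omega'$.

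In the resulting cyclic sequence, any $m$ consecutive vertices contain an edge of colour $c$ in the coordinates $J\cup\{m\}$. Discarding the other coordinates, whose vertices stay unused, leaves one monochromatic tight cycle of $G$. It covers all vertices that paths of type $\tau$ took from $Z$. By (c), the capacity of the absorber built for $\tau$ is respected. Each $P$ has equally many vertices in all $m$ parts, and those in $X_m$ left $Z$ in Step 1, so \eqref{eq:rule} holds. The cost is $O(1)$ per type.
\end{proof}

The last lemma deals with a large defect.

\begin{lemma}\label{lem:extend}
Suppose that a frame of order $s$ has strength $K\ge\rho^2$ and defect at least $\eta$, where $\eta\ge\max\{K^{-1/2},\exp(-\rho^6)\}$. At cost $O(\rho\log\rho)$ we can either achieve $|Z|\le n_0$, or obtain a frame of order $s+1$ and strength $\rho^2$ in which $E_1$ has grown by a factor of at most $\rho^2/\eta$.
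\end{lemma}

\begin{proof}
Let $n=|Z|$. Let $Z^*$ be the set of $z\in Z$ that form an independent set with at least $\eta|\Omega|/2$ elements of $\Omega$, so $|Z^*|\ge\eta n/2$. If $|Z^*|\ge\rho^{C_2}$, set aside an absorber in $Z^*$ given by Lemma \ref{lem:absorber}, with flexible set $X_{s+1}$. Put $E_{s+1}=1$ and $E_i^+=\rho^2E_i/\eta$ for $i\le s+1$. The independent tuples have density at least $\eta/2$ in $\Omega\times X_{s+1}$. By Lemma \ref{lem:expander}, they contain a $(2|X_i|/E_i^+)$-thick set $\Omega^+$.

We claim that it suffices to reach
\begin{equation}\label{eq:target}
|Z|\le(\eta/\rho)^Bn
\end{equation}
without touching $X_{s+1}$, where $B$ is a large integer constant. If $|Z^*|<\rho^{C_2}$, then \eqref{eq:target} forces $Z=\emptyset$. Otherwise, note that $|X_i|/E_i^+\ge K^2\eta n/\rho^2\ge4n$ for $i\le s$, while at most $2n$ further vertices of $X_i$ become used. Also, the size and capacity of $X_{s+1}$ are at least $\eta n/(2\rho^{C_2})$. So, once \eqref{eq:target} holds, the unused tuples of $\Omega^+$ and the numbers $E_i^+$ form a frame of strength $\rho^2$, and the new capacity is at least $2|Z|$.

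If $\eta\ge1/\rho$, then Lemma \ref{lem:greedy} gives \eqref{eq:target} or $|Z|\le n_0$ at cost $O(\rho\log\rho)$. If $\eta<1/\rho$, we try to apply Lemma \ref{lem:round} to the old frame $6B$ times, with $\sqrt\eta$ in place of $\eta$. Each application multiplies $|Z|$ by at most $3\sqrt\eta\le\eta^{1/3}$, so together they give \eqref{eq:target}. The attempt fails only if the defect exceeds $\sqrt\eta$ at some point. In that case we leave any new absorber untouched for good, and start the proof again with $\sqrt\eta$ in place of $\eta$. Each attempt costs $O(\rho)$, and after $O(\log\rho)$ restarts we have $\eta\ge1/\rho$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:complete}(i)}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Start with $Z=V(G)$ and the frame of order $0$. We work in phases, each of which begins with a frame of strength $K=\rho^2$. The whole process stops when $Z$ becomes empty, or when Lemma \ref{lem:extend} returns $|Z|\le n_0$.

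A \emph{round with floor $\eta_0$} is the following operation. Put $\eta=\max\{K^{-1/2},\eta_0\}$. If the defect exceeds $\eta$, apply Lemma \ref{lem:extend} and end the phase. Otherwise apply Lemma \ref{lem:round}. As long as $K\le\eta_0^{-2}$, this divides $|Z|$ by at least $K^{1/3}$, so we can replace $K$ by $K^{1+1/(3C_3)}$. A phase consists of two steps, unless it ends earlier.

\step{Step 1 (Large leftover)}
Skip this step if $|Z|\le n_1$. Otherwise perform rounds with floor $1/K_1$ until $K\ge K_1^2$, which takes $O(\log\rho)$ rounds. Then apply Lemma \ref{lem:hub} and reset $K$ to $K_1$. If we still have $|Z|>n_1$, apply Lemma \ref{lem:extend} with $\eta=1/2$ and end the phase.

To check the hypothesis of Lemma \ref{lem:hub}, note that all earlier phases ended in Step 1. Each of them multiplied $E_1$ by at most $2\rho^2K_1$, so $E_1\le(2\rho^2K_1)^\alpha\le\exp(\rho^4)$.

\step{Step 2 (Small leftover)}
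Now $|Z|\le n_1$. Perform rounds with floor $\eta_0=\exp(-\rho^6)$. After $O(\log\rho)$ rounds we have $\eta=\eta_0$. The next round empties $Z$, because $3\eta_0n_1<1$.

\medskip
Each phase costs $O(\rho\log\rho)$, and each phase but the last raises the order of the frame. The order never exceeds $\alpha$. So we obtain a partition into $O(\alpha\rho\log\rho)+n_0$ monochromatic tight cycles, which gives the stated bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}(i)]
Here $\alpha=k-1$ and $\rho=O(r)$. Set aside an absorber of capacity $t\ge n/\rho^{C_2}$, and choose disjoint subsets $X_1,\dots,X_{k-1}$ of size $\lfloor t/k\rfloor$ in its flexible set. Let $B$ be a large constant. If $C$ is large enough, then $n/\rho^B\ge n_0$, so Lemma \ref{lem:greedy} achieves $|Z|\le n/\rho^B$ at cost $O(\rho\log\rho)$. Now $t\ge2k|Z|$, and $\Omega=X_1\times\dots\times X_{k-1}$ with all $E_i=2$ is a frame of strength $\rho^2$. Run one phase as above. The defect is always $0$, so Lemma \ref{lem:extend} is never used and the phase ends with $Z=\emptyset$.
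\end{proof}

\section{The proof of the lower bound}\label{sec:lower}

Li and Wang \cite{LW} give each vertex a random injection from vertex classes to colours. One end of an edge supplies a class, and the other end turns it into a colour. We build on this idea. The new feature is that every vertex of an edge plays the second role in turn, with fresh randomness for each possible history. This makes all vertices hard to cover at once.

We may assume that $r$ is large in terms of $k$. Let $m$ be the largest integer with $(k^k+2^k)m^{k+1}\le r$.

\subsection{The colouring}

For $j\in[k]$, a \emph{history for round $j$} is a sequence $(L,a^1,b^1,\dots,a^{j-1},b^{j-1})$, where $L$ is a $k$-subset of $[m]$, $a^i\in[m]^{k-1}$ and $b^i\in[km]$. Each vertex $v$ receives the following random data, all items being independent:
\begin{itemize}
\item a uniform \emph{label} in $[m]$ and a uniform \emph{weight} in $[m^{k+1}]$;
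\item for each history $h$, a uniform number $a_v(h)\in[m]$;
\item for each history $h$, a map $b_v(h,\cdot)\colon[m]^{k-1}\to[km]$ that takes distinct values on any two arguments differing in exactly one coordinate. Its values are chosen in a fixed order, each uniformly among those still allowed. At least $m$ values are always allowed.
\end{itemize}

Consider an edge whose labels are distinct and form the set $L$. Its vertex with the $j$-th smallest label is \emph{player $j$}. Start with $h_1=(L)$. In round $j=1,\dots,k$, the players $v$ other than player $j$ announce, in order, their numbers $a_v(h_j)$, which form a vector $a^j$. We call $(h_j,a^j)$ the \emph{$j$-th question}. Player $j$, say $u$, announces $b^j=b_u(h_j,a^j)$, and we put $h_{j+1}=(h_j,a^j,b^j)$. The \emph{transcript} of the edge is $h_{k+1}$, and its colour is
\[
\Big(\sum_{\ell\in L}\ell\bmod m,\ b^1,\dots,b^k\Big).
\]

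Edges with a repeated label use a separate set of colours. The colour of such an edge records the sum of its weights modulo $m^{k+1}$, and the sequence of multiplicities of the labels that occur in it, in increasing order of label. In total there are at most $(k^k+2^k)m^{k+1}\le r$ colours.

A vertex \emph{fits} a transcript or question \emph{as player $i$} if its label is the $i$-th smallest element of $L$ and its data agree with all announcements of player $i$ recorded there.

\begin{lemma}\label{lem:structure}
Every monochromatic tight path $P$ with at least one edge satisfies one of the following, where $|P|$ is its number of vertices.
\begin{enumerate}[(i)]
\item At least $|P|/2k$ of its vertices have the same label and the same weight.
\item All its edges have the same transcript. Every vertex of $P$ fits it as some player, and for each $i$ at least $|P|/2k$ vertices of $P$ fit it as player $i$.
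\end{enumerate}
\end{lemma}

\begin{proof}
Let $e,e'$ be consecutive edges, with $e\setminus e'=\{u\}$ and $e'\setminus e=\{v\}$. Note that each residue class of positions modulo $k$ contains at least $|P|/2k$ vertices.

Suppose that the edges have repeated labels. Then $u$ and $v$ have equal weights. If the label of $u$ is repeated in $e$, then all labels of $e$ occur in $e'$, and the equal multiplicity sequences force $u$ and $v$ to have the same label. The same holds if the label of $v$ is repeated in $e'$. So the set of repeated labels is constant along $P$. A vertex of the first edge with a repeated label therefore shares its label and weight with its whole residue class, which gives (i).

Otherwise the colour shows that $u$ and $v$ have equal labels, so they are the same player $i$. Suppose that the histories of $e$ and $e'$ agree before round $j$. Then their vectors $a^j$ are equal if $j=i$. If $j\ne i$, these vectors differ in at most one coordinate and receive the same answer from the same vertex, so they are equal too. The values $b^j$ agree because they are part of the colour. By induction the transcripts are equal, which gives (ii).
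\end{proof}

\subsection{Proof of Theorem \ref{thm:complete}(ii)}

Put $T=(\log m)/(4k)$, and let $\cT$ be a set of at most $Tm^{k+1}$ transcripts. A $j$-th question is \emph{heavy} if it occurs in more than $\frac12m^{k-j+1}$ members of $\cT$. A member of $\cT$ is \emph{light} if none of its questions is heavy. Call a vertex \emph{special} if, for some $j$, it fits a heavy $j$-th question as player $j+1$ (modulo $k$). Call it \emph{missed} if it fits no light member of $\cT$ as any player.

\begin{lemma}\label{lem:prob}
A vertex is special with probability at most $2kT/m$, and missed with probability at least $m^{-1/2}$.
\end{lemma}

\begin{proof}
There are at most $2Tm^j$ heavy $j$-th questions. To fit one as a given player other than $j$, a vertex must match a label and $j$ announcements. This has probability at most $m^{-j-1}$, which proves the first statement.

For the second, expose the label of $v$. For each $L$ in which this label is the $j$-th smallest, also expose $a_v(h)$ for all histories $h$ for rounds before $j$ that start with $L$. This determines the \emph{live} questions, meaning the $j$-th questions (for any $j$) that $v$ fits as player $j$. A given $j$-th question $q$ is live with probability $m^{-j}$. Let $x_q$ be $m^{-(k-j+1)}$ times the number of light members of $\cT$ in which $q$ occurs. Then $x_q\le1/2$, and $\sigma=\sum_{q\text{ live}}x_q$ satisfies
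\[
\Ex\sigma\le k|\cT|m^{-k-1}\le kT.
\]

Now go through the live questions, respecting the order in which the values of each map $b_v(h,\cdot)$ were chosen. At $q$, expose $b_v(q)$ and the numbers $a_v(h)$ for all histories $h$ extending $q$. None of these has been exposed before. To fit a given transcript through the $j$-th question $q$, the vertex must match $k-j+1$ of them, each with conditional probability at most $1/m$. So, given the past, $v$ fits some light transcript through $q$ with probability at most $x_q$. Since $1-x\ge4^{-x}$ on $[0,1/2]$, Jensen's inequality shows that $v$ is missed with probability at least
\[
\Ex\prod_{q\text{ live}}(1-x_q)\ge\Ex\,4^{-\sigma}\ge4^{-kT}\ge m^{-1/2}.\qedhere
\]
\end{proof}

There are $m^{O(1)}$ transcripts, and hence $\exp(O(m^{k+1}\log^2m))$ choices for $\cT$. Since $n\ge r^2\ge m^{k+4}$, Chernoff's bound and a union bound give an outcome with the following properties. For every $\cT$, the proportions of special and of missed vertices are within $1/m$ of their expectations. Moreover, at most $2n/m^{k+2}$ vertices have any given label and weight.

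Take at most $Tm^{k+1}$ disjoint monochromatic tight paths in this colouring, and let $\cT$ be the set of transcripts of their edges. Paths without an edge cover at most $n/m$ vertices. Paths as in Lemma \ref{lem:structure}(i) cover at most $4kTn/m$ vertices. In a path whose transcript is not light, at least a $1/2k$ fraction of the vertices are special, so such paths cover $O(Tn/m)$ vertices. The remaining paths contain no missed vertex. Hence at least
\[
\big(m^{-1/2}-O(m^{-1}\log m)\big)n>0
\]
vertices are uncovered. As $Tm^{k+1}=\Omega(r\log r)$ and every tight cycle has a spanning tight path, the proof is complete.\qed

\end{document}
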